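\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\coh}{\mathrm{H}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Obar}{\overline{\mathcal{O}}{}^{\times}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\APic}{\overline{\mathrm{Pic}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spf}{Spf}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
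\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{ex}[Thm]{Example}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\subjclass[2020]{Primary 14C22, 14G22; Secondary 14F30, 14D20, 14C25}
\keywords{variational Tate conjecture, Gauss--Manin connection, bad reduction, twisted sheaves, Berkovich spaces}

\title[Variation of divisor classes with arbitrary reduction]{The $p$-adic variational Hodge and Tate problems for divisors with arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study flat sections of the second de Rham cohomology of a smooth projective family over a connected $p$-adic analytic space. Suppose that such a section is a rational divisor class on one fiber, or on a good reduction of one fiber. We show that it is then a rational divisor class on every fiber where it lies in $\Fil^1$, and on the reduction of every fiber with good reduction. Nothing is assumed about the reduction of the remaining fibers. Earlier variational theorems required smooth or semistable reduction. As a consequence, the Tate conjecture for divisors on good reductions is invariant under deformations in characteristic zero with constant periods. We also show that a section of this kind continues across the end of an annulus, after an \'etale cover, exactly when it is bounded. The proof exponentiates the $(0,2)$-part of the section to an analytic gerbe and uses moduli of semistable twisted sheaves on an arbitrary flat formal model.
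\end{abstract}

\maketitle
\begingroup
\small
\tableofcontents
\endgroup

\section{Introduction}

Let $K$ be a complete discretely valued field of characteristic zero, with ring of integers $\Or_K$ and perfect residue field $k$ of characteristic $p>0$. Let $f\colon Y\to S$ be a smooth projective family over a smooth connected $K$-analytic space, and let $v$ be a section of $\cH=\mathrm{R}^2f_*\Omega^\bullet_{Y/S}$ which is flat for the Gauss--Manin connection. A basic problem is to decide how far the algebraicity of $v$ propagates: if $v$ is a divisor class at one point of $S$, what can be said at the other points?

Over $\mathbb{C}$ the answer is classical. A flat section which is rational at one point is rational everywhere, so by the Lefschetz $(1,1)$-theorem it is a divisor class wherever it lies in $\Fil^1$. This gives the codimension one case of Grothendieck's variational Hodge conjecture (\cite{Gro66}). Over $K$ there is no rational local system to carry the class from one fiber to another.

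When the family has good reduction, the special fiber supplies a substitute. Berthelot--Ogus show that a line bundle on a smooth special fiber lifts, up to a power of $p$, if and only if its crystalline class lies in $\Fil^1$ (\cite[Thm.\ 3.8]{BO83}). This solves the problem inside one residue disc. It is the codimension one case of the $p$-adic variational Hodge conjecture (see \cite{BEK14}, \cite{MP12}). To pass from one residue disc to another one needs the variational Tate conjecture in crystalline cohomology. Morrow formulated it and proved it for divisors in smooth projective families in characteristic $p$ (\cite{Mor19}).

Logarithmic methods reach semistable reduction. Yamashita extended the theorem of Berthelot--Ogus to semistable models (\cite{Yam11}), and Lazda--P\'al extended Morrow's theorem to semistable degenerations of smooth varieties in characteristic $p$ (\cite{LP19}). A general family falls outside these results. Two points of $S$ may reduce to different components of a model of $S$, and the fibers may degenerate in an uncontrolled way along every component in between.

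In this paper we solve the problem for divisors with no hypothesis on the reduction, in all dimensions and for all primes $p$.

\subsection{Main results.} By the \emph{class of a $\Q$-divisor} we mean a rational combination of first Chern classes of line bundles. A \emph{good reduction} of a fiber $Y_s$ is the special fiber of a smooth proper formal model of $Y_s$. We view its crystalline cohomology inside $\coh^2_{\dR}(Y_s)$ through the Berthelot--Ogus isomorphism.

For every fiber, whatever its reduction, there is a $\Q$-subspace of \emph{divisorial classes} in $\coh^2_{\dR}(Y_s)$ (Definition \ref{def:divisorial}). These are the Chern classes of torsors under the sheaf of units modulo principal units. They take the place of the rational classes in the complex argument.

\begin{Thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $Y\to S$ be a smooth projective family over a smooth connected $K$-analytic space, and let $v$ be a flat section of $\cH$. If $v$ is divisorial at one classical point of $S$, then it is divisorial at every classical point.

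In particular, let $s,s'\in S$ be classical points and suppose that $v(s)$ is the class of a $\Q$-divisor on $Y_s$, or on a good reduction of $Y_s$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $v(s')\in\Fil^1$, then $v(s')$ is the class of a $\Q$-divisor on $Y_{s'}$.
\item If $Y_{s'}$ has a good reduction, then $v(s')$ is the class of a $\Q$-divisor on it.
\end{enumerate}
\end{Thm}

For algebraic families, (ii) is a variational Tate theorem in which the two varieties in characteristic $p$ are connected only through characteristic zero.

\begin{Cor}\label{cor:algebraic}
Let $X\to S$ be a smooth projective morphism with geometrically connected fibers, where $S$ is a smooth connected $K$-variety. Let $X_0$ and $X_0'$ be good reductions of the fibers at two closed points of $S$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item A class $\alpha\in\coh^2_{\dR}(X/K)$ restricts to the class of a $\Q$-divisor on $X_0$ if and only if it does so on $X_0'$.
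\item Suppose that $\mathrm{R}^2f_*\Q_\ell$ has finite geometric monodromy, where $\ell\ne p$. Then $X_0$ and $X_0'$ have the same geometric Picard number. If $k$ is finite, the Tate conjecture for divisors holds for $X_0$ over all finite extensions if and only if it holds for $X_0'$ over all finite extensions.
\end{enumerate}
\end{Cor}

\begin{Rem}
Over $\mathbb{C}$, the hypothesis in (ii) says that the period map of $\coh^2$ is locally constant. The Hodge conjecture would then give an algebraic correspondence between the two fibers, and (ii) would follow. Our proof does not construct one.

The corollary also applies to surfaces whose reductions have rational double points. By Artin's simultaneous resolution (\cite{Art74a}), the minimal resolution of such a reduction becomes a good reduction after a finite extension of $K$. Only the two fibers in question need to be resolved.
\end{Rem}

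Theorem \ref{thm:intro} starts from a flat section on all of $S$. Our second theorem determines when a flat section can be continued further. Let $S$ be a smooth curve without boundary and let $E=\{r<|z|<1\}\subset S$ be an open annulus. The subannuli $\{\rho<|z|<1\}$ are called the \emph{ends} of $E$, and we say that $E$ \emph{abuts} a point $x\in S$ if every neighborhood of $x$ contains an end. A section of $\cH$ over $E$ is \emph{bounded at $x$} if its coordinates in a basis of $\cH$ near $x$ are bounded on some end.

\begin{Thm}[Theorem \ref{thm:bounded}]\label{thm:intro2}
Suppose that $E$ abuts $x$, and let $v$ be a flat section of $\cH$ over $E$ which is divisorial at one classical point. Then $v$ extends from an end of $E$ to a flat section over an \'etale neighborhood of $x$ if and only if it is bounded at $x$.
\end{Thm}

This is the counterpart, for arbitrary reduction, of the criteria in \cite{Mor19} and \cite{LP19} for a line bundle to deform over $k[\![z]\!]$. The simplest illustration of both theorems is a family in which every fiber has bad reduction.

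\begin{ex}[Tate curves]
Fix $q\in K$ with $0<|q|<1$. Let $S=\{|u-1|<1\}$ and $Y_u=E_q\times E_{qu}$, where $E_q=\mathbb{G}_m/q^{\Z}$. The bundle $\coh^1_{\dR}(E_{qu})$ has a basis $\omega_u,e_u$ in which $\omega_u$ spans $\Fil^1$ and
\[\nabla e_u=0,\qquad \nabla\omega_u=e_u\otimes\dlog u.\]
Hence the map
\[\varphi_u\colon \coh^1_{\dR}(E_{qu})\to\coh^1_{\dR}(E_q),\qquad e_u\mapsto e_1,\quad \omega_u\mapsto\omega_1+\log(u)e_1\]
is flat. It defines a flat section of $\cH$ which is a divisor class at $u=1$. This section lies in $\Fil^1$ exactly when $u$ is a root of unity, say of order $p^n$. As Theorem \ref{thm:intro} predicts, $\varphi_u$ is then algebraic: it is induced by $p^{-n}$ times the isogeny $z\mapsto z^{p^n}$. The denominators are unbounded, so rational coefficients are necessary. The function $\log u$ is unbounded, so the section does not continue past the boundary of $S$.
\end{ex}

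Our results concern codimension one only. They also require a family in characteristic zero, so they do not contain Morrow's theorem for families which do not lift.

\subsection{Proof outline.} It suffices to prove Theorem \ref{thm:intro} when $S$ is an affinoid curve. A divisorial class spreads out to a small neighborhood of its fiber, so $v$ is divisorial at uncountably many points. The difficulty is to leave this neighborhood.

Choose any flat projective formal model of the family. After multiplying $v$ by a power of $p$, its image in $\coh^2(Y,\Or)$ is represented by a \v{C}ech cocycle $t$ divisible by $p^2$. The cocycle $\exp(t)$ defines a gerbe, which need not be torsion on the generic fiber and is trivial on the special fiber. Where $v$ is divisorial, a multiple of $v$ is the class of a line bundle twisted by a power of this gerbe.

Langton's algorithm (\cite{Lgt75}) extends such a line bundle to a twisted sheaf whose special fiber is an ordinary semistable sheaf. Semistable sheaves are bounded even on non-reduced schemes (\cite{Lan04a}), so countably many formal moduli stacks of finite type account for all these points. One of the stacks contains a closed locus which dominates $S$ and on which the Chern class is the given multiple of $v$. After flattening, the image of this locus is open. It is also closed, because the stack of semistable sheaves is universally closed. Hence the image is all of $S$.

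For Theorem \ref{thm:intro2}, we make the same construction over a polydisc bundle in $\cH$. The graph of a bounded section has a limit point over $x$, and compactness shows that this point is divisorial. Spreading out from it gives the extension.

Several of these ideas have precedents. The exponential sequence and the sheaf of units modulo principal units are taken from Heuer's work (\cite{Heu22}, \cite{Heu21}), and Proposition \ref{prop:good} is a variant of his description of their cohomology in the case of good reduction. Artin used formal Brauer classes to show that Picard numbers are constant in families of supersingular K3 surfaces (\cite{Art74b}). Moduli of twisted sheaves on algebraic gerbes were developed by Lieblich (\cite{Lie07}). What we use here is that the gerbe disappears on the special fiber, so the untwisted boundedness theorems apply to it.

\subsection*{Organization of the paper.} Section \ref{sec:classes} introduces divisorial classes and relates them to twisted line bundles and to crystalline Chern classes. Section \ref{sec:moduli} constructs the formal moduli of twisted sheaves and uses them to parametrize divisorial classes. Section \ref{sec:main} proves Theorem \ref{thm:intro} and Corollary \ref{cor:algebraic}. Section \ref{sec:bounded} proves Theorem \ref{thm:intro2}.

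\subsection*{Notations.} We use the following conventions.
\begin{itemize}
\item Analytic spaces are good, separated, strictly analytic Berkovich spaces (\cite{Ber93}). The completed residue field at $x$ is $H(x)$, and $x$ is \emph{classical} if $H(x)$ is finite over $K$. Smoothness is meant in the rigid sense, so a smooth space may have a boundary. We write $Z_G$ for $Z$ with its G-topology.
\item A \emph{family} $f\colon Y\to S$ is a smooth morphism with geometrically connected fibers which is projective over an affinoid neighborhood of each point. The sheaves $\cH$ and $\mathrm{R}^2f_*\Or=\cH/\Fil^1$ are locally free and commute with base change, by relative GAGA and \cite[Th.\ 5.5]{Del68}. The image of $v\in\cH$ in $\mathrm{R}^2f_*\Or$ is $v^{0,2}$.
\item Formal schemes are separated and topologically of finite type over $\Or_K$. A \emph{formal model} is in addition flat over $\Or_K$. We write $\fY_n=\fY\otimes\Z/p^n$.
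\item Semistability is Gieseker semistability in the sense of \cite[\S1.2]{HL10}. In particular, semistable sheaves are pure.
\end{itemize}

\section{Divisorial classes}\label{sec:classes}
We define divisorial classes and record their formal properties (Section \ref{sub:exp}). We then express them through twisted line bundles (Section \ref{sub:twisted}) and identify them in the case of good reduction (Section \ref{sub:good}).

\subsection{The exponential sequence.}\label{sub:exp}
Let $Z$ be an analytic space over a complete extension of $K$. On an affinoid $V$, the logarithm
\[\{g\in\Or(V):|g-1|_{\sup}<1\}\longrightarrow\Or(V)\]
has torsion kernel and cokernel. Tensoring with $\Q$ and inverting it gives an injective map $\exp\colon\Or\to\Or^\times_\Q\coloneqq\Or^\times\otimes\Q$. We define $\Obar$ by the exact sequence
\begin{equation}\label{eq:exp}
0\to\Or\xrightarrow{\ \exp\ }\Or^\times_\Q\to\Obar\to0,
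\end{equation}
both on $Z$ and on $Z_G$. The stalk of $\Obar$ at $y\in Z$ is
\begin{equation}\label{eq:stalk}
\bigl(H(y)^\times/\{g:|g-1|<1\}\bigr)\otimes\Q.
\end{equation}
Set $\APic(Z)=\coh^1(Z,\Obar)$. For $Z$ compact we have an exact sequence
\begin{equation}\label{eq:les}
\Pic(Z)\otimes\Q\to\APic(Z)\xrightarrow{\ \partial\ }\coh^2(Z,\Or)\to\coh^2(Z,\Or^\times_\Q).
\end{equation}

\begin{Lemma}\label{lem:top}
For $Z$ compact, the map $\APic(Z)\to\coh^1(Z_G,\Obar)$ is an isomorphism.
\end{Lemma}
\begin{proof}
Coherent cohomology is the same on $Z$ and $Z_G$, and line bundles on $Z_G$ are locally trivial on $Z$ (\cite[\S1.3]{Ber93}). So the projection $\nu\colon Z_G\to Z$ satisfies $\nu_*\Or^\times_\Q=\Or^\times_\Q$ and $\mathrm{R}^1\nu_*\Or^\times_\Q=0$. The comparison map on $\coh^i(\Or^\times_\Q)$ is therefore bijective for $i=1$ and injective for $i=2$. Apply the five lemma to \eqref{eq:exp}.
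\end{proof}

Now let $Y\to S$ be a family. Place the complex $[\Or\to\Or^\times_\Q]$ in degrees $0$ and $1$, so that its second hypercohomology group is $\APic(Y)$. The pair $(\mathrm{id},\dlog)$ maps this complex to $\Omega^\bullet_{Y/S}$. We obtain a $\Q$-linear map, compatible with base change,
\[c\colon\APic(Y)\to\Gamma(S,\cH).\]
In \v{C}ech terms, a $1$-cochain of units $g$ with coboundary $\exp(t)$ defines an element of $\APic(Y)$, and $c$ sends it to the class of $(t,\dlog g)$. We choose signs so that $c(\xi)^{0,2}=\partial\xi$ and so that $c$ restricts to the first Chern class on $\Pic(Y)$.

\begin{Def}\label{def:divisorial}
Let $Y$ be smooth and projective over a complete extension $L$ of $K$. A class in $\coh^2_{\dR}(Y/L)$ is \emph{divisorial} if it lies in $c(\APic(Y))$.
\end{Def}

\begin{Lemma}\label{lem:basic}
Let $Y/L$ be as above and let $v\in\coh^2_{\dR}(Y/L)$.
\begin{enumerate}[label=\emph{(\roman*)}]
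\item $v$ is the class of a $\Q$-divisor if and only if it is divisorial and lies in $\Fil^1$.
\item If $v$ becomes divisorial over a finite extension $L'/L$, then it is divisorial.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (i) follows from \eqref{eq:les} and $c(\xi)^{0,2}=\partial\xi$. For (ii), pushforward along the finite map $Y_{L'}\to Y$ is exact. The trace on $\Or$ and the norm on $\Or^\times_\Q$ therefore give a map $\mathrm{Nm}\colon\APic(Y_{L'})\to\APic(Y)$. Since $\dlog\circ\,\mathrm{Nm}=\mathrm{Tr}\circ\dlog$, an equality $c(\xi)=v$ over $L'$ gives $c(\mathrm{Nm}\,\xi)=[L':L]v$.
\end{proof}

\begin{Lemma}\label{lem:spread}
Let $f\colon Y\to S$ be a family and let $s\in S$ be any point. Every element of $\APic(Y_s)$ extends to an element $\xi\in\APic(Y_N)$ for some open neighborhood $N$ of $s$. If $S$ is smooth over $K$, then $c(\xi)$ is flat.
\end{Lemma}
\begin{proof}
The space underlying $Y_s$ is $f^{-1}(s)$, with the same completed residue fields. By \eqref{eq:stalk}, the restriction of $\Obar_Y$ to it is $\Obar_{Y_s}$. Since $f$ is a proper map of locally compact Hausdorff spaces, topological proper base change gives
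\[\APic(Y_s)=\varinjlim_{N\ni s}\APic(Y_N).\]
If $S$ is smooth, then $(\mathrm{id},\dlog)$ also maps $[\Or\to\Or^\times_\Q]$ to the absolute complex $\Omega^\bullet_{Y_N/K}$. So $c(\xi)$ comes from the de Rham cohomology of the total space, and such a section is flat.
\end{proof}

\subsection{Twisted line bundles.}\label{sub:twisted}
Let $\fY$ be a formal model of $Y$. Fix a finite affine open cover $\{\fY_i\}$ and a \v{C}ech $2$-cocycle $t=(t_{ijk})$ with values in $p^2\Or_{\fY}$. Then $\exp(t_{ijk})$ converges to a section of $1+p^2\Or_\fY$.

\begin{Def}
A \emph{$t$-twisted sheaf} on $\fY$ consists of coherent sheaves $F_i$ on $\fY_i$ and isomorphisms $\phi_{ij}\colon F_j\to F_i$ on overlaps, such that $\phi_{ij}\phi_{jk}=\exp(t_{ijk})\phi_{ik}$. Pulling back the cover and the units $\exp(t_{ijk})$, we use the same definition on schemes and formal schemes over $\fY$ and on analytic spaces over $Y$. On non-noetherian schemes, the $F_i$ are required to be finitely presented.
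\end{Def}

On a scheme where $p=0$, a twisted sheaf is an ordinary sheaf. If $M$ is a $t$-twisted line bundle on $Y$, the $\Obar$-torsors associated with the $M_i$ glue, because $\exp(t_{ijk})$ is trivial in $\Obar$. By Lemma \ref{lem:top} we get a class
\[\xi_M\in\APic(Y),\qquad \partial\xi_M=[t].\]
It depends only on the isomorphism class of $M$. The construction works over any compact analytic space mapping to $Y$, and is compatible with pullbacks and tensor products.

A \emph{lattice} in $M$ is a twisted sheaf on $\fY$ without $p$-torsion whose generic fiber is $M$.

\begin{Lemma}\label{lem:twist}
Suppose that $Y$ is smooth and projective over a finite extension of $K$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $\xi\in\APic(Y)$ and $\partial\xi=[t]$, then $m\xi=\xi_M$ for some $m\geq1$ and some $mt$-twisted line bundle $M$.
\item Every twisted line bundle on $Y$ has a lattice.
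\end{enumerate}
\end{Lemma}
\begin{proof}
For (i), the class of $\exp(t)$ vanishes in $\coh^2(Y_G,\Or^\times)\otimes\Q$ by \eqref{eq:les}. So the gerbe defined by $\exp(mt)$ is trivial for some $m\geq1$, which means that there is an $mt$-twisted line bundle $M$. By \eqref{eq:les} again, $m\xi-\xi_M$ comes from $\Pic(Y)\otimes\Q$. Replacing $M$ by a power and tensoring with an ordinary line bundle removes this difference.

For (ii), suppose that a lattice $F$ has been constructed on $\mathfrak{V}=\fY_1\cup\dots\cup\fY_{i-1}$. The subsheaves $\phi_{ij}(F_j)\subset M_i$ for $j<i$ agree on overlaps, since $\exp(t)$ consists of units of $\Or_\fY$. They define an ordinary lattice $G$ in $M_i$ over $\mathfrak{V}\cap\fY_i$. Choose a lattice $G'$ in $M_i$ over the affine $\fY_i$, scaled so that $p^nG'\subset G\subset G'$ on the overlap for some $n$. Extend $G/p^nG'$ to a coherent subsheaf of $G'/p^nG'$ on $\fY_i$. Its preimage in $G'$ extends $F$ over $\mathfrak{V}\cup\fY_i$.
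\end{proof}

\subsection{The case of good reduction.}\label{sub:good}

\begin{Prop}\label{prop:good}
Let $Y$ be smooth and projective over a finite extension $L/K$, and let $\fY$ be a smooth proper formal model over $\Or_L$ with special fiber $Y_0$. The divisorial classes on $Y$ are exactly the classes of $\Q$-divisors on $Y_0$.
\end{Prop}
\begin{proof}
The kernel of $\Or^\times_{\fY_2}\to\Or^\times_{Y_0}$ is killed by a power of $p$. So every line bundle on $Y_0$ has a power which lifts to $\fY_2$. Lift the transition functions of a line bundle on $\fY_2$ to units $g_{ij}$ on an affine cover of $\fY$. Their coboundary is $\exp(t)$ with $t$ divisible by $p^2$. The cocycle $(t,\dlog g)$ represents the crystalline Chern class under the Berthelot--Ogus isomorphism (\cite[\S3]{BO83}). Hence that class is divisorial.

Conversely, let $\xi\in\APic(Y)$. After passing to a multiple, $\partial\xi$ is represented by a cocycle $t$ with values in $p^2\Or_\fY$. Passing to a further multiple, Lemma \ref{lem:twist} gives $\xi=\xi_M$ for a $t$-twisted line bundle $M$ with a lattice $F$. The double dual of $F$ is invertible because $\fY$ is regular. Trivializing it on a finer cover gives units $g_{ij}$ on $\fY$ with coboundary $\exp(t)$. By the first paragraph, $c(\xi)$ is the crystalline class of the line bundle on $Y_0$ which they define.
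\end{proof}

\section{Formal moduli of twisted sheaves}\label{sec:moduli}
The goal of this section is Proposition \ref{prop:param}, which parametrizes divisorial classes by countably many affinoids. We first find semistable lattices (Section \ref{sub:langton}) and then construct charts for their moduli (Section \ref{sub:charts}). The special fibers here may be reducible and non-reduced.

\subsection{Semistable lattices.}\label{sub:langton}
We use two boundedness results on a polarized projective scheme over a field. First, pure sheaves with a fixed Hilbert polynomial and with maximal slope bounded above form a bounded family (\cite[\S4]{Lan04a}). Second, in a bounded family of $d$-dimensional sheaves, the pure $d$-dimensional quotients with slope bounded above form a bounded family (\cite[Lem.\ 1.7.9]{HL10}).

\begin{Prop}\label{prop:langton}
Let $L/K$ be finite and let $\fY$ be a flat closed formal subscheme of a projective space over $\Or_L$, with smooth connected generic fiber $Y$ of dimension $d$. Every $t$-twisted line bundle $M$ on $Y$ has a lattice whose special fiber is semistable of dimension $d$.
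\end{Prop}
\begin{proof}
Let $\varpi$ be a uniformizer of $L$, and write $\overline F=F/\varpi F$ for a lattice $F$. This is an ordinary sheaf of dimension $d$ on the special fiber $Y_0$.

We first make $\overline F$ pure. Let $D\subset\overline F$ be the maximal subsheaf of dimension less than $d$, and put $F'=\varpi^{-1}\ker(F\to\overline F/D)$. Then $F\subset F'$ and $F'/F\simeq D$. Repeating this gives an increasing chain of lattices which agree with $F$ at the generic points of $Y_0$.

On $\fY_i=\Spf A$, embed the module of sections of $F_i$ in $A^n$. The coordinates of a section of any member of the chain lie in $A[1/p]$, and they lie in $A_{\mathfrak p}$ for every minimal prime $\mathfrak p$ of $\varpi A$. The integral closure $\widetilde A$ of $A$ in the regular ring $A[1/p]$ is normal, and it is finite over $A$ by excellence. Its height one primes containing $\varpi$ define components of dimension $d$, so they lie over minimal primes of $\varpi A$. The coordinates therefore lie in $\widetilde A$. Thus the chain stabilizes on each $\fY_i$, and we reach a lattice with $D=0$.

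Now let $F^0$ be a lattice with pure special fiber, and suppose that no lattice has semistable special fiber. Given $F^n$, let $B^n\subset\overline{F^n}$ be the maximal destabilizing subsheaf, and put
\[G^n=\overline{F^n}/B^n,\qquad F^{n+1}=\ker(F^n\to G^n).\]
Multiplication by $\varpi$ gives the first map in an exact sequence
\begin{equation}\label{eq:langton}
0\to G^n\to\overline{F^{n+1}}\to B^n\to0.
\end{equation}
So all $\overline{F^n}$ are pure and have the same Hilbert polynomial.

Write $\mathsf p$ for the reduced Hilbert polynomial. Every nonzero subsheaf of $G^n$ has reduced Hilbert polynomial smaller than $\mathsf p(B^n)$. By \eqref{eq:langton} we get $\mathsf p(B^{n+1})\leq\mathsf p(B^n)$, and equality forces $B^{n+1}\to B^n$ to be injective. The two boundedness results show that the $\overline{F^n}$, and then the $G^n$, form bounded families. Hence the $B^n$ have only finitely many Hilbert polynomials. After discarding finitely many steps, all maps $B^{n+1}\to B^n$ are isomorphisms. By \eqref{eq:langton}, so are the maps
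\[\varpi\colon F^n/F^{n+1}=G^n\longrightarrow G^{n+1}=F^{n+1}/F^{n+2}.\]

It follows that $Q_n=F^0/F^n$ is flat over $\Or_L/\varpi^n$ and that $Q_{n+1}/\varpi^n=Q_n$. The limit $Q$ is an $\Or_L$-flat twisted quotient of $F^0$ with special fiber $G^0$. By flatness its generic fiber has $d$-dimensional support, and this support is all of $Y$. A quotient of a line bundle with full support on a reduced space is the line bundle itself. The kernel of $F^0\to Q$ therefore has zero generic fiber, so it is zero. This contradicts $B^0\neq0$.
\end{proof}

\subsection{Charts for the moduli stack.}\label{sub:charts}
Let $\fT$ be a formal scheme, flat over $\Or_K$, and let $\fY$ be a $\fT$-flat closed formal subscheme of a projective space over $\fT$. Fix a cocycle $t$ on $\fY$ as in Section \ref{sub:twisted}, and a polynomial $P$.

Let $\cM_n$ be the stack over $\fT_n$ whose objects over a scheme $R$ are the $t$-twisted sheaves on $\fY\times_\fT R$ which are flat over $R$ and whose geometric fibers are semistable with Hilbert polynomial $P$. This makes sense because the geometric fibers are ordinary sheaves. We have $\cM_{n+1}\otimes\Z/p^n=\cM_n$, and the construction commutes with base change in $\fT$.

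\begin{Lemma}\label{lem:stack}
The stack $\cM_n$ is algebraic and of finite type over $\fT_n$, with affine diagonal. The map $|\cM_1|\to|\fT|$ is closed.
\end{Lemma}
\begin{proof}
We may assume that $\fT$ is affine. The cocycle $\exp(t)$ is torsion on $\fY_n$. By Gabber's theorem, a torsion Brauer class on a scheme with an ample line bundle comes from an Azumaya algebra (\cite[Thm.\ 4.2.1]{CTS21}). So twisted sheaves on $\fY_n$ are equivalent to modules over an Azumaya algebra $\mathcal A$, compatibly with base change.

The stack of flat coherent sheaves on $\fY_n/\fT_n$ is algebraic and locally of finite type, with affine diagonal (\cite[Chapter ``Quot and Hilbert spaces'']{Stacks}). The $\mathcal A$-module structures on such a sheaf $F$ form a closed subscheme of the affine scheme $\mathrm{Hom}(\mathcal A\otimes F,F)$. Hence the stack of flat twisted sheaves has the same properties. Semistability is an open condition, and it can be tested modulo $p$.

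Finally, $\cM_1$ is the usual stack of semistable sheaves. By \cite[Thm.\ 4.1]{Lan04b} it is the quotient of a scheme of finite type by a general linear group, and this action has a good quotient which is projective over $\fT_1$. This gives quasi-compactness and the last assertion.
\end{proof}

\begin{Lemma}\label{lem:chart}
There are an affine formal scheme $\fW\to\fT$ and a $\fW$-flat $t$-twisted sheaf $F$ on $\fY\times_\fT\fW$ such that the induced maps $\fW_n\to\cM_n$ are smooth and surjective.
\end{Lemma}
\begin{proof}
Choose an affine scheme $\fW_1$ with a smooth surjection onto $\cM_1$. A smooth map from an affine scheme to an algebraic stack lifts, along any first order thickening of the stack, to a smooth map from an affine scheme (\cite[Tag 0CKI]{Stacks}). This gives compatible smooth surjections $\fW_n\to\cM_n$. The limit of their coordinate rings is $p$-adically complete and topologically of finite type. Let $\fW$ be its formal spectrum. The universal sheaves form a twisted sheaf $F$, which is flat over $\fW$ by the local criterion for flatness.
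\end{proof}

\subsection{Parametrizing divisorial classes.}
In the next statement the section $v$ need not be flat.

\begin{Prop}\label{prop:param}
Let $T$ be an affinoid, let $Y\subset\mathbb{P}^e_T$ be a family over $T$, and let $v\in\Gamma(T,\cH)$. There is a countable collection of morphisms of affinoids $W_\lambda\to T$ with the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The class $v(x)$ is divisorial at every point $x$ in the image of some $W_\lambda$.
\item Every classical point $x$ at which $v(x)$ is divisorial lies in the image of some $W_\lambda$.
\item For every morphism $U\to T$ from a smooth connected affinoid curve, the map $W_\lambda\times_TU\to U$ either has finite image or is surjective.
\end{enumerate}
\end{Prop}
\begin{proof}
We may assume that the fibers have constant dimension $d$ and constant Hilbert polynomial. The family defines a map from $T$ to the generic fiber of the completion of a Hilbert scheme, which is projective over $\Or_K$. By Raynaud's theorem (\cite[Thm.\ 4.1]{BL93a}) this map extends to a formal model $\fT$ of $T$. Pulling back the universal subscheme gives a flat projective model $\fY\to\fT$. After multiplying $v$ by a power of $p$, the class $v^{0,2}\in\coh^2(Y,\Or)$ is represented by a cocycle $t$ with values in $p^2\Or_\fY$.

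Let $\lambda=(m,P)$, where $m\geq1$ and $P$ is a numerical polynomial of degree $d$. Apply Section \ref{sub:charts} to $mt$ and $P$ to get $\cM_n$, $\fW$ and $F$. Let $W$ be the generic fiber of $\fW$.

Since $F$ is flat over $W$ and $Y_W\to W$ is smooth, the sheaves $F_i$ are perfect on $Y_W$. Their rank $r$ is a locally constant function on $W$. A classical point of $W$ comes from an $\Or_L$-point of $\fW$. The corresponding twisted sheaf is $\Or_L$-flat with $d$-dimensional special fiber, so its generic fiber is $d$-dimensional. Thus $r>0$. The determinants of the $F_i$ (\cite{KM76}) form an $rmt$-twisted line bundle $\det F$ over each connected component of $W$. Set
\[\xi=\frac{1}{rm}\,\xi_{\det F}\in\APic(Y_W),\qquad W_\lambda=\{c(\xi)=v\}\subset W.\]
As the zero locus of a section of $\cH$, the space $W_\lambda$ is a closed affinoid subspace of $W$.

For (i), a nonempty fiber of $W_\lambda\to T$ over $x$ is strictly affinoid over $H(x)$. It therefore has a point whose residue field is finite over $H(x)$. Now apply Lemma \ref{lem:basic} (ii).

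For (ii), the point $x$ gives an $\Or_L$-point of $\fT$, where $L=H(x)$. By Lemma \ref{lem:twist} (i) we have $mv(x)=c(\xi_M)$ for some $mt$-twisted line bundle $M$ on $Y_x$. By Proposition \ref{prop:langton}, $M$ has a lattice with semistable special fiber, say with Hilbert polynomial $P$. This lattice defines compatible objects of $\cM_n(\Or_L/p^n)$ for $\lambda=(m,P)$. After a finite unramified extension of $L$, the object over the residue field lifts to $\fW_1$. By smoothness, the whole system then lifts to an $\Or_L$-point of $\fW$. At the resulting point of $W$, the sheaf $F$ is isomorphic to $M$. So this point lies in $W_\lambda$.

For (iii), extend $U\to T$ to a morphism of formal models $\fU\to\fT$. Base-change $\cM_n$ and $\fW$ to $\fU$, and $W$ and $W_\lambda$ to $U$, keeping the same notation. Let $W'$ be the reduced union of those irreducible components of $W_\lambda$ which are not contained in a fiber over $U$. If $W'$ is empty, the image of $W_\lambda$ is finite. Assume that it is nonempty.

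The algebra $\Or(W')$ is torsion-free over the Dedekind domain $\Or(U)$, so $W'\to U$ is flat. Let $\fW'\subset\fW$ be the unique $\Or_K$-flat closed formal subscheme with generic fiber $W'$. A flat morphism of generic fibers has a flat strict transform after an admissible blow-up of the base (\cite[Thm.\ 4.1]{BL93b}). Replacing $\fU$ by such a blow-up, we may assume that $\fW'\to\fU$ is flat. Its image is then open and nonempty.

We claim that this image is also closed. The schemes $\fW_n\times_{\cM_n}\fW_n$ form a formal scheme $\mathfrak R$, with two smooth projections $q_1,q_2\colon\mathfrak R\to\fW$ over $\fU$ and an isomorphism $q_1^*F\simeq q_2^*F$. On generic fibers we get $q_1^*\xi=q_2^*\xi$, and hence
\[q_1^{-1}(W_\lambda)=q_2^{-1}(W_\lambda).\]
By smoothness, $q_j^{-1}(W')$ is reduced and flat over $U$. The rest of $q_j^{-1}(W_\lambda)$ lies over finitely many points of $U$. So $q_j^{-1}(W')$ is the reduced union of the components of $q_j^{-1}(W_\lambda)$ not contained in a fiber, and it is independent of $j$. The formal scheme $q_j^{-1}(\fW')$ is $\Or_K$-flat with this generic fiber. Therefore
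\[q_1^{-1}(\fW')=q_2^{-1}(\fW').\]
This says that $|\fW'|$ is the preimage of a subset of $|\cM_1|$. That subset is closed, since $\fW_1\to\cM_1$ is open and surjective. Lemma \ref{lem:stack}, applied over $\fU$, proves the claim.

Since $U$ is connected, so is $\fU$. Hence $\fW'\to\fU$ is flat and surjective. Its fiber over any $\Or_L$-point of $\fU$ is nonempty and flat over $\Or_L$, so it has nonempty generic fiber. Thus the image of $W'\to U$ contains all classical points. This image is compact and the classical points are dense, so it is all of $U$.
\end{proof}

\section{Propagation along flat sections}\label{sec:main}
We now combine Lemma \ref{lem:spread} with Proposition \ref{prop:param} to prove Theorem \ref{thm:intro}, and then deduce the statements about algebraic families.

\subsection{Proof of the main theorem.}

\begin{Thm}\label{thm:main}
Let $Y\to S$ be a family over a smooth connected $K$-analytic space, and let $v$ be a flat section of $\cH$. If $v(s)$ is divisorial at one classical point $s$, then $v(s')$ is divisorial at every classical point $s'$. Moreover:
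\begin{enumerate}[label=\emph{(\roman*)}]
\item if $v(s')\in\Fil^1$, then it is the class of a $\Q$-divisor on $Y_{s'}$;
\item $v(s')$ is the class of a $\Q$-divisor on every good reduction of $Y_{s'}$.
\end{enumerate}
The hypothesis holds if $v(s)$ is the class of a $\Q$-divisor on $Y_s$ or on a good reduction of $Y_s$.
\end{Thm}
\begin{proof}
Suppose first that $S$ is an affinoid curve over which $Y$ is projective. By Lemma \ref{lem:spread}, there are a neighborhood $N$ of $s$ and an element $\xi\in\APic(Y_N)$ with $c(\xi)(s)=v(s)$. The section $c(\xi)-v$ is flat and vanishes at $s$. Since $K$ has characteristic zero, its Taylor expansion at $s$ vanishes, and so it is zero near $s$. Thus $v$ is divisorial at uncountably many classical points.

Apply Proposition \ref{prop:param} with $T=S$. By part (ii) of that proposition, some $W_\lambda\to S$ has infinite image. By part (iii) it is surjective, and by part (i) the class $v(s')$ is divisorial for every $s'$.

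In general, $s$ and $s'$ are joined by a finite chain of connected affinoid neighborhoods over which $Y$ is projective, with consecutive members sharing a classical point. Any two classical points of a connected affinoid are joined by a finite chain of images of connected affinoid curves (\cite[Prop.\ 6.1.1]{dJ95}). Normalizing their irreducible components, we may take these curves smooth. The pullback of $v$ to each of them is flat. The case of curves and Lemma \ref{lem:basic} (ii) now carry divisoriality from $s$ to $s'$.

The remaining assertions follow from Lemma \ref{lem:basic} (i) and Proposition \ref{prop:good}.
\end{proof}

\subsection{Algebraic families.}

\begin{proof}[Proof of Corollary \ref{cor:algebraic}]
For (i), the class $\alpha$ defines a flat section of $\cH$ on the connected space $S^{\mathrm{an}}$. Apply Theorem \ref{thm:main} in both directions.

For (ii), we may replace $K$ by a finite extension and $S$ by a connected component of a finite \'etale cover. So we may assume that $S$ is geometrically connected, that the two points $s,s'$ are $K$-rational, and that $\mathrm{R}^2f_*\Q_\ell$ is geometrically constant. Descend the family to a finitely generated field and embed that field in $\mathbb{C}$. The comparison theorems and the regularity of the Gauss--Manin connection show that $\cH$ has a basis of algebraic flat sections.

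These sections give an isomorphism $\coh^2_{\dR}(X_s)\simeq\coh^2_{\dR}(X_{s'})$. By Theorem \ref{thm:main}, it identifies the two spaces of divisorial classes over every finite extension of $K$. The crystalline Chern class is injective on the N\'eron--Severi group tensored with $\Q$. So by Proposition \ref{prop:good}, over a large enough extension the $\Q$-dimensions of these spaces are the geometric Picard numbers of $X_0$ and $X_0'$. The two numbers are therefore equal.

Suppose now that $k$ is finite. The Tate conjecture for divisors holds over all finite extensions exactly when the geometric Picard number equals the dimension of the space of classes in $\coh^2(-,\Q_\ell(1))$ fixed by some open subgroup of the Galois group. Since the local system is geometrically constant, its fibers at $s$ and $s'$ are isomorphic as Galois representations. By smooth and proper base change, these fibers are the cohomology groups of the two reductions. So the dimension in question is also the same for $X_0$ and $X_0'$.
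\end{proof}

\begin{ex}
Let $Z$ be a smooth projective threefold over $K$, with no condition on its reduction. Let $H$ and $H'$ be smooth members of a very ample linear system on $Z$, each with a good reduction. Apply Corollary \ref{cor:algebraic} (i) to the family of smooth members. It shows that a class in $\coh^2_{\dR}(Z/K)$ is algebraic on the reduction of $H$ if and only if it is algebraic on the reduction of $H'$. The two reductions need not lie in a common model of $Z$.
\end{ex}

\section{Continuation of bounded sections}\label{sec:bounded}
In this section $S$ is a smooth $K$-analytic curve without boundary, $Y\to S$ is a family, and $E=\{r<|z|<1\}\subset S$ is an open annulus abutting $x\in S$. We first show that a map from $E$ to an affinoid has a limit as $|z|\to1$.

\begin{Lemma}\label{lem:limit}
Let $\gamma\colon E\to T$ be a morphism to an affinoid. There is a point $w\in T$ such that the preimage of every neighborhood of $w$ contains an end of $E$.
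\end{Lemma}
\begin{proof}
For $h\in\Or(T)$, the function $h\circ\gamma=\sum a_nz^n$ is bounded on $E$. So the $|a_n|$ are bounded, and they decay exponentially as $n\to-\infty$. Suppose that $h\circ\gamma\neq0$. Since $K$ is discretely valued, there is a least index $n_0$ at which $|a_n|$ is maximal. The term of index $n_0$ strictly dominates all others when $|z|$ is close to $1$. Thus
\[|h(\gamma(y))|=|a_{n_0}|\,|z(y)|^{n_0}\]
for all $y$ in some end. In all cases $|h(\gamma(y))|$ tends to $\max_n|a_n|$ as $|z(y)|\to1$. These limits define a bounded multiplicative seminorm on $\Or(T)$, that is, a point $w$. It has the required property because the functions $|h|$ generate the topology of $T$.
\end{proof}

\begin{Thm}\label{thm:bounded}
Let $v$ be a flat section of $\cH$ over $E$ which is divisorial at one classical point. The following are equivalent.
\begin{enumerate}[label=\emph{(\roman*)}]
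\item $v$ is bounded at $x$.
\item There are an \'etale morphism $Z\to S$, a point $w\in Z$ over $x$, a flat section $\widetilde v$ of $\cH$ over $Z$, and a section $\gamma\colon E'\to Z$ over an end $E'$ of $E$, such that $\gamma(E')$ abuts $w$ and $\gamma^*\widetilde v=v$.
\end{enumerate}
\end{Thm}
\begin{proof}
If (ii) holds, the coordinates of $\widetilde v$ are bounded near $w$, which gives (i).

Assume (i). Choose an affinoid neighborhood $U$ of $x$ over which $Y$ is projective and $\cH$ has a basis $e_1,\dots,e_b$. Replace $E$ by an end and rescale the basis, so that $E\subset U$ and $v=\sum h_je_j$ with $|h_j|\leq1$. Let $T$ be the product of $U$ with the closed unit polydisc with coordinates $y_1,\dots,y_b$. Pull the family back to $T$ and set
\[\widetilde v=\sum_j y_je_j\in\Gamma(T,\cH),\qquad \gamma=(\mathrm{id},h_1,\dots,h_b)\colon E\to T.\]
Then $\gamma^*\widetilde v=v$. Let $w\in T$ be the limit point given by Lemma \ref{lem:limit}. It lies over $x$.

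Apply Proposition \ref{prop:param} to $\widetilde v$. By Theorem \ref{thm:main}, $v$ is divisorial at all classical points of $E$. Fix a closed affinoid subannulus of $E$. By Proposition \ref{prop:param} (ii), the map $\gamma$ sends infinitely many of its points into the image of a single $W_\lambda$. Part (iii), applied to each larger closed affinoid subannulus, shows that this image contains $\gamma(E)$. The image is compact, so it contains $w$. By part (i), $\widetilde v(w)$ is divisorial.

By Lemma \ref{lem:spread}, there are an open neighborhood $N$ of $w$ in $S\times\mathbb{A}^{b,\mathrm{an}}$, lying over $U$, and an element $\xi\in\APic(Y_N)$ such that
\[c(\xi)=\sum_j\tau_je_j\]
is flat and $\tau_j(w)=y_j(w)$ for all $j$. The family and the basis are pulled back from $S$, so flatness gives $\partial\tau_j/\partial y_i=0$. Define
\[Z=\{y_1=\tau_1,\ \dots,\ y_b=\tau_b\}\subset N.\]
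The Jacobian of these equations with respect to the $y_i$ is the identity, so $Z\to S$ is \'etale. The space $Z$ contains $w$, and on it $\widetilde v$ equals the flat section $c(\xi)$.

It remains to check that $\gamma$ maps an end into $Z$. By Lemma \ref{lem:limit} it maps some end $E'$ into $N$. Write $(y_j-\tau_j)\circ\gamma=\sum a_nz^n$ on $E'$. As $\rho\to1$, the Gauss norms $\max_n|a_n|\rho^n$ tend to $|(y_j-\tau_j)(w)|=0$. Hence all $a_n$ vanish, and $\gamma(E')\subset Z$.
\end{proof}

\end{document}
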